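\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fc}{\mathfrak c}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\sn}{\mathsf s}
\DeclareMathOperator{\sech}{sech}

\begin{document}

\title{Elastic kink collisions in non-integrable scalar field models}
\author{Claude}
\date{Autonomous unpublished manuscript}

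\begin{abstract}
For every speed $\nu\in[0,1)$ we construct real-analytic periodic potentials, different from the sine-Gordon potential, whose scalar field equation on the line has an exactly elastic kink--antikink collision at speed $\nu$. If $\nu>0$, the same equation has an exactly elastic kink--kink collision. Thus an elastic collision does not force integrability. The kinks of these models have no threshold resonance, and they may have an internal mode.

In the null structures found by Chen and L\"uhrmann near the sine-Gordon kink, a resonant source is divisible by the symbol that vanishes at the resonance. We impose a similar divisibility on the full nonlinear source and treat it as an equation for the potential. A second null structure leads to a degenerate bifurcation problem, whose solutions are the periodic potentials.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

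\subsection{Kinks in scalar field models}
A real scalar field on the line with potential $W\ge0$ obeys
\begin{equation}\label{eq:field}
\partial_t^2\phi-\partial_x^2\phi+W'(\phi)=0,\qquad (t,x)\in\R\times\R .
\end{equation}
The nondegenerate zeros of $W$ are the vacua. Two neighboring vacua are joined by a kink, that is, an increasing solution of $K'=\sqrt{2W(K)}$. Reflection in $x$ gives an antikink, and Lorentz boosts set both in motion.

We write the sine-Gordon potential as $W_0(\phi)=\frac12\sin^2\phi$, so that $2\phi$ solves the sine-Gordon equation in its usual form. For $0<\nu<1$ and $\gamma=(1-\nu^2)^{-1/2}$ this model has the solutions \cite{PS}
\begin{equation}\label{eq:PS}
2\arctan\Big(\frac{\sinh\gamma\nu t}{\nu\cosh\gamma x}\Big),\qquad
\pi+2\arctan\Big(\frac{\nu\sinh\gamma x}{\cosh\gamma\nu t}\Big).
\end{equation}
They describe a kink--antikink collision and a kink--kink collision. Both are \emph{elastic}: as $t\to-\infty$ and as $t\to+\infty$, the solution converges in the energy norm to a sum of two kinks or antikinks of speed $\nu$. No energy is lost to radiation.

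\subsection{Motivation: Does elasticity force integrability?}
Elastic collisions are commonly regarded as a signature of complete integrability. In a non-integrable model, colliding solitons are expected to radiate. We refer to \cite{Martel} for the mathematical side of this expectation, and to \cite{CSW,KM} for the physical side. For \eqref{eq:field} the question is the following.

\medskip
\emph{If a model with an analytic potential has an elastic two-kink collision, must it be the sine-Gordon model?}
\medskip

An elastic collision has to emit no radiation at any wave number, which is a continuum of conditions on $W$. We show that these conditions can nevertheless be met, at any prescribed speed, by real-analytic periodic potentials other than $W_0$.

\subsection{Main results}
Fix $0\le\nu<1$ and put
\[
\gamma=\frac1{\sqrt{1-\nu^2}},\qquad \mu=\frac{1+\nu^2}{1-\nu^2},\qquad
d(t)=\begin{cases}\gamma\nu t-\log\nu,&\nu>0,\\ \log 2t,&\nu=0.\end{cases}
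\]
For a function $g(t,x)$ we write $\|g(t)\|_{E}=\|g(t)\|_{H^1(\R)}+\|\partial_tg(t)\|_{L^2(\R)}$.

\begin{theorem}\label{thm:main}
Let $0\le\nu<1$. For every sufficiently small real $\eps$ there is an even, periodic, real-analytic potential $W\colon\R\to[0,\infty)$ with
\begin{equation}\label{eq:expansion}
W(\phi)=\tfrac12\sin^2\phi+\eps\sin^4\phi\,\big(\mu+\tfrac89\cos\phi\big)+O(\eps^2),\qquad |\phi|\le8,
\end{equation}
such that the following holds.
\begin{itemize}
\item[(1)] Vacua: the zeros of $W$ are the integer multiples of a number $\omega=\pi+O(\eps^2)$. The potential is even about each of them, and $W''=1$ there. Below, $K$ is a suitable translate of the kink from $0$ to $\omega$.
\item[(2)] Elastic kink--antikink collision: \eqref{eq:field} has a real-analytic solution of finite energy with $\phi(-t,x)=-\phi(t,x)$ and, for large $t$,
\[
\big\|\phi-K(d+\gamma x)-K(d-\gamma x)+\omega\big\|_E\le Ce^{-d(t)} .
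\]
\item[(3)] Elastic kink--kink collision: if $\nu>0$, then \eqref{eq:field} has a real-analytic solution of finite energy with $\phi(-t,x)=\phi(t,x)$ and, for large $t$,
\[
\big\|\phi-K(d+\gamma x)+K(d-\gamma x)-\omega\big\|_E\le Ce^{-d(t)} .
\]
\item[(4)] Spectrum: if $\eps\ne0$, the operator $\mathcal H=-\partial_x^2+W''(K)$ has no threshold resonance, that is, $\mathcal Hg=g$ has no nonzero bounded solution. It has an eigenvalue in $(0,1)$ if and only if $\eps<0$.
\end{itemize}
\end{theorem}

\begin{remark}
The kink of any potential $A\sin^2(c\phi)$ has a threshold resonance. So by (4), $W$ is not a rescaled sine-Gordon potential when $\eps\neq0$. The nonlinear equations \eqref{eq:field} with higher symmetries are the Liouville, sine-Gordon, sinh-Gordon and Tzitz\'eica equations \cite{ZS}, and it is in this sense that our models are non-integrable.
\end{remark}

\begin{remark}
The time symmetries in (2) and (3) give the asymptotics as $t\to-\infty$. In (3) the two kinks bounce off each other. In (2) the outgoing pair is the image of the incoming pair under $\phi\mapsto-\phi$, as in \eqref{eq:PS}. For $\nu=0$ the solution in (2) is a strongly interacting kink--antikink pair, in the sense of \cite{JKL}, in both time directions.
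\end{remark}

Without periodicity there is much more freedom.

\begin{theorem}\label{thm:jets}
Let $0\le\nu<1$, $L\ge9$ and $N\ge2$. Let $P=\frac12\phi^2+w_2\phi^4+\dots+w_N\phi^{2N}$ be a real polynomial whose coefficients are sufficiently close to the Taylor coefficients of $W_0$. Then $P$ is the Taylor polynomial of an even potential $W$, holomorphic on $\{|\phi|<L\}$ and nonnegative on $(-L,L)$, which has a kink $K$ from $0$ to a vacuum $\omega$ and satisfies statement {\rm(2)} of Theorem~\ref{thm:main}.
\end{theorem}

The potentials depend on $\nu$, and we claim nothing about their collisions at other speeds. We do not obtain entire potentials. The theorems do not decide the question for a fixed model such as $\phi^4$ or $\phi^6$.

\subsection{References}
Inelasticity was proved by Martel and Merle for the quartic KdV equation \cite{MM1,MM2} and for the energy-critical wave equation in five dimensions \cite{MM3}. Mu\~noz \cite{Mu} showed that for small solitons of very different sizes, only the integrable generalized KdV equations have elastic collisions. Perelman \cite{Pe} studied collisions for nonlinear Schr\"odinger equations.

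For \eqref{eq:field}, solutions that are pure multi-kinks in \emph{one} time direction are constructed in \cite{CJ} for distinct velocities and in \cite{JKL,JL} for zero velocities. For the stability of a single kink see \cite{KMMV,CL,CLY}.

\medskip
\noindent{\it Closely related articles.}
Moutinho \cite{Mo1,Mo2} proved that slow kink--kink collisions in the $\phi^6$ model are elastic up to errors smaller than any power of the speed. Ferreira and Zakrzewski \cite{FZ} observed nearly elastic collisions in deformations of the sine-Gordon model. To our knowledge, no exactly elastic collision was known for a smooth potential that differs from sine-Gordon on the range of the solution.

The rigidity theorems for breathers \cite{BMW,D1,D2,Ki,Ma} concern families of solutions, or solutions of a special form. Expansions in powers of a soliton profile, which we also use, appear in \cite{Ki}. First and second variations around explicit sine-Gordon solutions are the main tool of \cite{D1,D2}.

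A divisibility similar to ours appears in the work of Chen and L\"uhrmann \cite{CL}. They found that the resonant quadratic sources near a sine-Gordon kink are multiples of the corresponding phases, so that one may divide by the phase. Here the divisibility is a condition that we impose, to all orders, and the potential is the unknown.

\subsection{Organization of the paper}
Section~\ref{sec:overview} describes the argument. Section~\ref{sec:prelim} introduces coordinates adapted to a collision. In Section~\ref{sec:main} we state two propositions and deduce the theorems from them. The first proposition is proved in Section~\ref{sec:construction}. The second is proved in Section~\ref{sec:periodic}, using the computations of Section~\ref{sec:variations}.

\section{Overview of the Proof}\label{sec:overview}

\subsection{The null structure as an equation for the potential}
Let $\vt$ be one of the solutions \eqref{eq:PS} and put $y=\vt_t^2-\vt_x^2+\sin^2\vt$. This quantity vanishes on a single moving kink, and it tends to zero far from the collision. We look for $\phi=U(\vt,y)$ with $U$ holomorphic for $y$ in a large disc. Every such solution is an elastic collision, because $U(\vt,0)$ is made of kinks of the new potential.

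With $f=W'$, equation \eqref{eq:field} takes the form
\begin{equation}\label{eq:overview}
(y-\sin^2\vt)\,U_{\vt\vt}=-f(U)+\text{terms with at most one $\vt$-derivative}.
\end{equation}
We regard this as an evolution in $\vt$. The symbol on the left vanishes inside the disc, at the real or complex points where a level curve of $\vt$ is tangent to a light ray. A holomorphic solution requires the right side to be divisible by this symbol. This is our null condition. It is one scalar condition for each level, and we have one number $f(s)$ to spend on each level.

After taking $s=U$ as an independent variable, the null condition eliminates $f$. What remains is a nonlocal Cauchy--Kovalevskaya problem. Its datum $U_\vt(0,y)$ is free, and this gives Theorem~\ref{thm:jets}.

\subsection{Periodicity and the second null structure}
The potential is periodic if $U(\pi,y)$ does not depend on $y$. To leading order for large $y$, the coefficient of $y^n$ evolves by $\partial_\vt^2+n^2$, so every mode is resonant on $[0,\pi]$. At first order all resonant sources cancel (Lemma~\ref{lem:first}). The derivative of the periodicity condition therefore vanishes identically.

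Its second derivative has a special zero $\beta_*$, at which it is triangular with an explicit nonzero diagonal (Lemma~\ref{lem:second}). To apply the implicit function theorem we need estimates without loss. These come from complex null coordinates, in which the equation is a semilinear wave equation on a circle.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and conventions}
We put $\lambda=\gamma\nu$, so that $\gamma^2=\frac{\mu+1}2$ and $\lambda^2=\frac{\mu-1}2$. We write $\Box=\partial_t^2-\partial_x^2$, $\langle g,h\rangle=g_th_t-g_xh_x$ and $D=y\partial_y$. A holomorphic function is called real if it is real at real points. Constants may depend on $\nu$. We abbreviate
\[
\fa=\sin^2\vt,\qquad \fb=\sin\vt\,(\mu+\cos\vt),\qquad \fc=1+2\mu\cos\vt+\cos^2\vt,
\]
and define
\begin{equation}\label{eq:B}
\cB=y(\partial_\vt^2+D^2)+\cP,\qquad
\cP=-\fa\,\partial_\vt^2-2\fb\,D\partial_\vt-\fc\,D^2+\fa\,D-\sin\vt\cos\vt\,\partial_\vt .
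\end{equation}

\subsection{Collision coordinates}
Let $\sigma=\pm1$, with $\sigma=-1$ allowed only if $\nu>0$. Put
\[
G(x)=\frac{e^{-\gamma x}+\sigma e^{\gamma x}}{2\gamma},\qquad F(t)=\frac{e^{\lambda t}-\sigma e^{-\lambda t}}{2\lambda},
\]
with $F=t$ if $\lambda=0$. Let $\psi_\pm=G\pm iF$ and define $\vt$ and $y$ by
\begin{equation}\label{eq:coords}
e^{i\vt}=\frac{\psi_+}{\psi_-},\qquad y=\frac{4\sigma}{\psi_+\psi_-}.
\end{equation}
For real $(t,x)$ we take $\vt=2\arg\psi_+$, with values in $(-\pi,\pi)$ if $\sigma=1$ and in $(0,2\pi)$ if $\sigma=-1$. These are the functions \eqref{eq:PS}, and $|y|\le4\gamma^2$.

\begin{lemma}\label{lem:coords}
Let $\ell=\log y$. At all real or complex points where $\psi_+\psi_-\neq0$,
\begin{equation}\label{eq:table}
\langle\vt,\vt\rangle=y-\fa,\quad \langle\vt,\ell\rangle=-\fb,\quad \langle\ell,\ell\rangle=y-\fc,\quad
\Box\vt=-\sin\vt\cos\vt,\quad \Box\ell=\fa .
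\end{equation}
Consequently $\Box\big[U(\vt,y)\big]=(\cB U)(\vt,y)$ for every holomorphic $U$.
\end{lemma}

\begin{proof}
We have $F'^2=\lambda^2F^2+\sigma$, $G'^2=\gamma^2G^2-\sigma$, $F''=\lambda^2F$ and $G''=\gamma^2G$. Since $G^2-F^2=\psi_+\psi_-\cos\vt$, it follows that
\begin{gather*}
\langle\psi_\pm,\psi_\pm\rangle=-\tfrac12\psi_+\psi_-(\mu+\cos\vt),\qquad
\langle\psi_+,\psi_-\rangle=2\sigma-\tfrac12\psi_+\psi_-(1+\mu\cos\vt),\\
\Box\psi_\pm=-\tfrac12(\psi_\pm+\mu\psi_\mp).
\end{gather*}
The functions $\chi_\pm=\ell\mp i\vt$ equal $-2\log\psi_\pm$ up to constants. Hence
\[
\langle\chi_\pm,\chi_\pm\rangle=-2(\mu+\cos\vt)e^{\mp i\vt},\quad
\langle\chi_+,\chi_-\rangle=2y-2-2\mu\cos\vt,\quad
\Box\chi_\pm=1-e^{\mp i\vt}\cos\vt .
\]
Sums and differences give \eqref{eq:table}. The last claim is the chain rule.
\end{proof}

\subsection{A uniqueness lemma}
Let $\vt_0\in\{0,\pi\}$ and $\tau=\vt-\vt_0$. Give the monomial $\tau^jy^m$ the \emph{weight} $j+2m$. The operator $\cB$ does not lower weights, and its weight-preserving part $\cB_0$ acts by
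\begin{equation}\label{eq:B0}
\cB_0(\tau^jy^m)=j(j-1)\,\tau^{j-2}y^{m+1}-\big(j^2+2(1+\mu\cos\vt_0)\,m(j+m)\big)\tau^jy^m .
\end{equation}

\begin{lemma}\label{lem:unique}
Let $Z,V,U$ be holomorphic near $(\vt_0,0)$, with $U_\vt(\vt_0,0)\ne0$, and let $h$ be holomorphic near $U(\vt_0,0)$. If $\cB Z+VZ=h(U)$ and $Z=Z_\vt=0$ on $\{\vt=\vt_0\}$, then $Z=0$ and $h=0$.

In particular, a holomorphic solution $(U,f)$ of $\cB U+f(U)=0$ with $U_\vt(\vt_0,0)\neq0$ is determined by the Cauchy data of $U$ on $\{\vt=\vt_0\}$.
\end{lemma}

\begin{proof}
Suppose $Z\ne0$. Among the monomials of lowest weight in $Z$, take the one $\tau^jy^m$ with the largest $m$. Then $j\ge2$. By \eqref{eq:B0}, the lowest weight part of $\cB Z+VZ$ contains $\tau^{j-2}y^{m+1}$ with a nonzero coefficient. But $h(U)$ is either zero or has a multiple of a power of $\tau$ as its lowest weight part. This is a contradiction, so $Z=0$ and then $h=0$.

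For two solutions $(U,f)$ and $(\tilde U,\tilde f)$ with the same data, apply this to $Z=\tilde U-U$, with $VZ=\tilde f(\tilde U)-\tilde f(U)$ and $h=f-\tilde f$.
\end{proof}

\section{Main Propositions and Proofs of the Theorems}\label{sec:main}

\subsection{The main propositions}
Fix $L\ge9$. Let $Y_r$ be the Banach space of bounded holomorphic functions on $\{|y|<2r\}$.

\begin{proposition}[Solution of the null condition]\label{prop:exist}
Let $r$ be sufficiently large. For $\beta$ near $0$ in $Y_r$ there are bounded holomorphic functions $U$ on $\{|\vt|<L-1,\ |y|<re^{-2L}\}$ and $f$ on $\{|s|<L\}$ such that
\begin{equation}\label{eq:U}
\cB U+f(U)=0,\qquad U(0,y)=0,\qquad U_\vt(0,y)=1+\beta(y).
\end{equation}
They depend holomorphically on $\beta$ in the supremum norms, and $U=\vt$, $f=W_0'$ for $\beta=0$. The function $U$ is odd in $\vt$, and $f$ is odd. Both are real if $\beta$ is real.
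\end{proposition}

\begin{proposition}[Periodic branch]\label{prop:periodic}
Let $r$ be sufficiently large and put $\beta_*(y)=y-\mu-\frac43$. There is a holomorphic curve $\beta_\eps=\eps\beta_*+O(\eps^2)$ in $Y_r$, real for real $\eps$, along which $U(\pi,y)$ is independent of $y$. Along this curve,
\begin{equation}\label{eq:zeta}
U(\vt,0)=\vt+\eps\zeta(\vt)+O(\eps^2),\qquad \zeta=-\tfrac\mu2\sin2\vt-\sin\vt-\tfrac19\sin3\vt .
\end{equation}
\end{proposition}

We always take $re^{-2L}>4\gamma^2$. For small real $\beta$ put $U_0=U(\cdot,0)$ and $W(s)=\int_0^sf$. At $y=0$, equation \eqref{eq:U} reads $f(U_0)=(\sin\vt\,\partial_\vt)^2U_0$. Therefore
\begin{equation}\label{eq:W}
W(U_0(\vt))=\tfrac12\sin^2\vt\;U_0'(\vt)^2 .
\end{equation}
Since $U_0'>0$ on $[-2\pi,2\pi]$, the zeros of $W$ in the image of this interval are the points $U_0(k\pi)$, and $W''=1$ there. Put
\[
\omega=U_0(\pi),\qquad K(x)=U_0(2\arctan e^x),\qquad K_1(x)=U_0(\pi+2\arctan e^x).
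\]
By \eqref{eq:W}, $K$ and $K_1$ are kinks, from $0$ to $\omega$ and from $\omega$ to $U_0(2\pi)$.

\begin{lemma}\label{lem:elastic}
For small real $\beta$, the function $\phi=U(\vt,y)$ is a real-analytic solution of \eqref{eq:field} of finite energy. It is odd in $t$ if $\sigma=1$ and even in $t$ if $\sigma=-1$. For large $t$,
\begin{equation}\label{eq:elastic}
\|\phi-K(d+\gamma x)-S_\sigma+\omega\|_E\le Ce^{-d(t)},\qquad S_1=K(d-\gamma x),\quad S_{-1}=K_1(\gamma x-d).
\end{equation}
\end{lemma}

\begin{proof}
The equation follows from Lemma~\ref{lem:coords}. The parity follows from that of $F$ and $U$. For fixed $t$, the pair $(\vt,y)$ tends exponentially to $(0,0)$ or $(2\pi,0)$ as $x\to\pm\infty$, together with its derivatives. So the energy is finite.

Let $t$ be large and put $d_*=\log(2\gamma F(t))$, which has a bounded derivative. Put
\[
\xi_1=e^{-d_*-\gamma x},\qquad \xi_2=\sigma e^{-d_*+\gamma x},\qquad J(\xi)=U_0(\pi-2\arctan\xi).
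\]
Then $G/F=\xi_1+\xi_2$, so $U_0(\vt)=J(\xi_1+\xi_2)$. Moreover $J(0)=\omega$, $J(\xi_1)=K(d_*+\gamma x)$, and $J(\xi_2)$ is $S_\sigma$ with $d_*$ in place of $d$.

Let $\rho=\min(|\xi_1|,|\xi_2|)=e^{-d_*-\gamma|x|}\le1$. The functions $J'$ and $(1+|\xi|)J''$ are bounded. By the mean value theorem,
\[
J(\xi_1+\xi_2)-J(\xi_1)-J(\xi_2)+J(0)
\]
and its derivatives under $\xi_1\partial_{\xi_1}$ and $\xi_2\partial_{\xi_2}$ are $O(\rho)$. Hence so are its first derivatives in $t$ and $x$.

Next, $F'^2+G'^2\le\gamma^2(F^2+G^2)$, so $\vt$ and $\log|y|$ have bounded gradients. Also $|y|\le C(e^{2d_*}+e^{2\gamma|x|})^{-1}\le C\rho$. Hence $\phi-U_0(\vt)$ and its gradient are $O(\rho)$.

This proves \eqref{eq:elastic} with $d_*$ in place of $d$. If $\nu=0$ then $d_*=d$. Otherwise $d_*-d$ and its derivative are $O(e^{-2\lambda t})$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Take $\beta=\beta_\eps$ from Proposition~\ref{prop:periodic}, so that $U(\pi,y)=\omega$.

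{\bf Step 1.} (Periodicity and collisions)
The operator $\cB$ is invariant under $\vt\mapsto2\pi-\vt$. So $2\omega-U(2\pi-\vt,y)$ and $-f(2\omega-s)$ also solve $\cB U+f(U)=0$, with the same Cauchy data on $\{\vt=\pi\}$. Lemma~\ref{lem:unique} gives
\[
U(2\pi-\vt,y)=2\omega-U(\vt,y),\qquad f(2\omega-s)=-f(s).
\]
Since $f$ is odd, it extends to a real-analytic function on $\R$ of period $2\omega$. Then $W$ is periodic and even about $0$ and $\omega$. Statement (1) follows from \eqref{eq:W} and $\zeta(\pi)=0$. We also get $K_1(x)=2\omega-K(-x)$, so (2) and (3) follow from Lemma~\ref{lem:elastic}.

By \eqref{eq:W} and \eqref{eq:zeta}, the coefficient of $\eps$ in $W$ is
\begin{equation}\label{eq:Wdot}
\dot W=\sin^2\vt\,\zeta'-\sin\vt\cos\vt\,\zeta=\sin^4\vt\,\big(\mu+\tfrac89\cos\vt\big).
\end{equation}
Here we used $\zeta=-\frac\mu2\sin2\vt-\frac43\sin\vt+\frac49\sin^3\vt$ and $\zeta'=-\mu\cos2\vt-\frac43\cos^3\vt$. This is \eqref{eq:expansion}.

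{\bf Step 2.} (Spectrum)
We use the Darboux factorization, as in \cite{KMMV}, and the standard weak coupling argument, compare \cite{Si}. Let $A=\partial_x-K''/K'$. Then $\mathcal H=A^*A$ and $AA^*=-\partial_x^2+K'(1/K')''$.

Write $1/K'=P\cosh x$. Here $P=1/U_0'(\vt)$ at $\vt=2\arctan e^x$, where $\cos\vt=-\tanh x$. Thus $AA^*=-\partial_x^2+1+V$ with
\[
V=\frac{P''+2\tanh x\,P'}{P}=\eps(4\mu-8\tanh x)\sech^4x+O(\eps^2e^{-|x|}).
\]
Let $\eta$ solve $\eta(x)=1+\int_{-\infty}^x(x-x')V(x')\eta(x')\,dx'$. Volterra iteration gives $\eta=1+O(\eps(1+x_+))$, and then
\[
\eta(x)=1+mx_++O(\eps),\qquad m=\int_\R V\eta=\tfrac{16}3\mu\eps+O(\eps^2).
\]
Every solution of $AA^*g=g$ that is bounded at $-\infty$ is a multiple of $\eta$. For $\eps\ne0$ the function $\eta$ is unbounded, so there is no nonzero bounded solution. A bounded solution of $\mathcal Hg=g$ gives the bounded solution $Ag$, so $Ag=0$ and $g=A^*Ag=0$.

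The function $\eta$ has a zero if and only if $\eps<0$. By Sturm's oscillation theorem, this is exactly when $AA^*$ has an eigenvalue below $1$. Such an eigenvalue is positive, because $1/K'\notin L^2$. The positive eigenvalues of $AA^*$ and $A^*A$ coincide, which proves (4). \qed

\subsection{Proof of Theorem~\ref{thm:jets}}
Apply Proposition~\ref{prop:exist} with $L+2$ in place of $L$ and with $\beta=\sum_{n\ge1}\beta_ny^n$. Write $f=s+\sum_{n\ge1}f_ns^{2n+1}$. Let $U^{(n)}$ be the part of $U$ of weight $2n+1$ at $\vt_0=0$, so that $U^{(0)}=\vt$. For $n\ge1$, equation \eqref{eq:U} gives
\[
(\cB_0+1)U^{(n)}=-f_n\vt^{2n+1}+\text{terms polynomial in }f_1,\dots,f_{n-1}\text{ and the }U^{(k)},\ k<n.
\]
By \eqref{eq:B0}, the operator $\cB_0+1$ is bidiagonal on the monomials of weight $2n+1$, and all entries on its two diagonals are nonzero. So it is invertible, and the preimage of $\vt^{2n+1}$ contains $\vt y^n$ with a nonzero coefficient. The coefficient of $\vt y^n$ in $U$ is $\beta_n$. By induction,
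\[
\beta_n=k_nf_n+p_n(f_1,\dots,f_{n-1}),\qquad k_n\ne0,
\]
with real polynomials $p_n$. The right sides vanish at the coefficients of $W_0'$.

Use these formulas to define $\beta_1,\dots,\beta_{N-1}$ from the coefficients of $P'$, and set $\beta_n=0$ for $n\ge N$. Then $\beta$ is small and real. By induction, $W$ has the Taylor polynomial $P$. Now apply \eqref{eq:W} and Lemma~\ref{lem:elastic}. \qed

\section{Solution of the Null Condition}\label{sec:construction}

This section proves Proposition~\ref{prop:exist}. The argument is a Cauchy--Kovalevskaya argument in the spirit of \cite{Ni}, carried out in a single Banach algebra.

\subsection{The hodograph equation}
Let $\Theta(s,y)$ be holomorphic and put $p=\Theta_s$, $q=D\Theta$. Suppose that $p\ne0$ and that $\phi(t,x)$ satisfies $\vt=\Theta(\phi,y)$. Then $p\,d\phi=d\vt-q\,d\ell$. By \eqref{eq:table}, with $\fa,\fb,\fc$ evaluated at $\Theta$,
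\[
p^2\langle\phi,\phi\rangle=y(1+q^2)-(\fa-2\fb q+\fc q^2),\qquad p\,\langle\phi,\ell\rangle=-\fb-(y-\fc)q .
\]
The chain rule gives
\[
\Box\vt=p\,\Box\phi+q\,\Box\ell+p_s\langle\phi,\phi\rangle+2Dp\,\langle\phi,\ell\rangle+Dq\,\langle\ell,\ell\rangle .
\]
Hence $-\Box\phi=y\cM+\cN$, evaluated at $s=\phi$, where
\begin{align*}
\cM&=\frac{1+q^2}{p^3}\,p_s-\frac{2q}{p^2}\,Dp+\frac{Dq}{p},\\
\cN&=-\frac{\fa-2\fb q+\fc q^2}{p^3}\,p_s+\frac{2(\fc q-\fb)}{p^2}\,Dp-\frac{\fc}{p}\,Dq+\frac{\fa q+\sin\Theta\cos\Theta}{p}.
\end{align*}
We need $y\cM+\cN$ to be a function of $s$ alone. Put $\Delta h=(h-h|_{y=0})/y$. The requirement is
\begin{equation}\label{eq:hodo}
\cM+\Delta\cN=0,\qquad\text{and then}\qquad f=\cN|_{y=0}.
\end{equation}
This is the null condition of Section~\ref{sec:overview}, with the potential eliminated.

\subsection{The functional setting}
Let $X$ be the space of series $h=\sum_{n\ge0}h_n(s)y^n$, with $h_n$ holomorphic on $\{|s|<L\}$ and
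\[
\|h\|=\sum_{n\ge0}r^n\sup_{|s|<L}e^{-2n|s|}\,|h_n(s)|<\infty .
\]
This is a Banach algebra. Its elements are holomorphic and bounded by $\|h\|$ for $|y|<re^{-2L}$. Let $Ih=\int_0^sh\,ds'$. Since $n\int_0^{|s|}e^{2n\tau}d\tau\le\frac12e^{2n|s|}$, the operator norms on $X$ satisfy
\begin{equation}\label{eq:ops}
\|I\|\le L,\qquad\|DI\|\le\tfrac12,\qquad\|\Delta\|\le e^{2L}/r .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:exist}]
We seek $\Theta=sb+I^2h$, where $b=(1+\beta)^{-1}$ and $h\in X$. Then
\[
p=b+Ih,\quad q=sDb+I(DI)h,\quad p_s=h,\quad Dp=Db+DIh,\quad Dq=sD^2b+(DI)^2h .
\]
By Cauchy's estimates, $b$, $Db$ and $D^2b$ are holomorphic $X$-valued functions of $\beta$ near $0\in Y_r$. So $\Psi(h,\beta)=\cM+\Delta\cN$ is a holomorphic map from a neighborhood of $(0,0)$ in $X\times Y_r$ to $X$.

At $(0,0)$ we have $\Theta=s$, $\cM=0$ and $\cN=\sin s\cos s$. Thus $\Psi(0,0)=0$. Linearizing,
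\[
\partial_h\Psi(0,0)=1+(DI)^2+\Delta(\cP+\cos2s)I^2,
\]
where $\cP$ is as in \eqref{eq:B} with $s$ in place of $\vt$. The coefficients of $\cP$ do not depend on $y$. So by \eqref{eq:ops}, the norm of $(\cP+\cos2s)I^2$ is bounded independently of $r$. For large $r$ we obtain $\|\partial_h\Psi(0,0)-1\|\le\frac12$. The implicit function theorem gives a solution $h$ of \eqref{eq:hodo} that is holomorphic in $\beta$ and vanishes at $\beta=0$.

For small $\beta$ we have $\|\Theta-s\|\le\frac12$ and $\|p-1\|\le\frac12$. For $|\vt|<L-1$ and $|y|<re^{-2L}$, the map $s\mapsto\vt+s-\Theta(s,y)$ is then a contraction of the disc $|s-\vt|\le\frac12$. Its fixed point $U(\vt,y)$ is bounded and holomorphic in $(\vt,y,\beta)$, and it has the Cauchy data in \eqref{eq:U}.

The function $\phi=U(\vt,y)$ satisfies $\Box\phi+f(\phi)=0$ by \eqref{eq:hodo}. The real points $(t,x)$ cover an open set of real pairs $(\vt,y)$. So Lemma~\ref{lem:coords} and analytic continuation give $\cB U+f(U)=0$. Oddness and reality follow from Lemma~\ref{lem:unique}, applied to the reflected and the conjugated solutions.
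\end{proof}

\section{First and Second Variations}\label{sec:variations}

We compute derivatives of $U$ with respect to $\beta$ at $\beta=0$, in polynomial directions. We have
\[
(\cB+\cos2\vt)\big(y^ng(\vt)\big)=y^{n+1}(g''+n^2g)+y^n\cP_ng,
\]
where $\cP_n$ is $\cP+\cos2\vt$ with $D$ replaced by $n$. Write $e_j=e^{ij\vt}$ and $\sn_j=\sin j\vt$. From \eqref{eq:B},
\begin{equation}\label{eq:Pn}
\cP_ne_j=\frac{j^2+n-3n^2}2\,e_j-\mu n\sum_\pm(n\pm j)\,e_{j\pm1}-\frac14\sum_\pm(n\pm j+2)(n\pm j-1)\,e_{j\pm2}.
\end{equation}
The same formula holds with $\sn_j$ in place of $e_j$.

Each variation $Z$ solves an equation $(\cB+\cos2\vt)Z=S+h(\vt)$ with prescribed Cauchy data at $\vt=0$. Suppose that these data and $S=\sum S_my^m$ are polynomials in $y$. Then the system
\begin{equation}\label{eq:rec}
Z_m''+m^2Z_m=S_{m+1}-\cP_{m+1}Z_{m+1},\qquad m\ge0,
\end{equation}
can be solved from the top degree downward. By Lemma~\ref{lem:unique}, the resulting polynomial $\sum Z_my^m$ is the variation.

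\subsection{The first variation}
The first variation in the direction $\dot\beta$ solves
\[
(\cB+\cos2\vt)Z=-\dot f(\vt),\qquad Z(0,y)=0,\qquad Z_\vt(0,y)=\dot\beta(y).
\]
The next lemma is the second null structure. It is reminiscent of the Painlev\'e property of the sine-Gordon equation \cite{WTC}.

\begin{lemma}\label{lem:first}
If $\dot\beta$ is a polynomial, then $Z_m$ is a sine polynomial for every $m\ge1$. In particular $Z(\pi,y)$ is independent of $y$.
\end{lemma}

\begin{proof}
Let $\cT_m$ be the space of finite sums $\sum_{j\ge m-1}c_je_j$, with real coefficients, such that
\[
c_{m+1}=(2m-1)(m+1)\,c_{m-1}.
\]
Note that $e_m\in\cT_m$. Let $m\ge2$ and $g=\sum c_je_j\in\cT_m$, and put $k=\mu mc_{m-1}-\frac12c_m$. By \eqref{eq:Pn}, $\cP_mg$ contains only frequencies $j\ge m-2$. Its coefficients of $e_{m-2}$, $e_{m-1}$ and $e_m$ are
\[
-k,\qquad \tfrac12\big(c_{m+1}-(2m-1)(m+1)c_{m-1}\big)=0,\qquad m(2m-1)k .
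\]
So the resonant frequencies $\pm(m-1)$ are absent, and $h''+(m-1)^2h=-\cP_mg$ has a solution with frequencies $j\ge m-2$. Its coefficients of $e_{m-2}$ and $e_m$ are $k/(2m-3)$ and $mk$. Hence $h\in\cT_{m-1}$.

We may assume that $\dot\beta$ is real. Take imaginary parts, and add a multiple of $e_{m-1}$ to match the Cauchy data. Downward induction in \eqref{eq:rec} gives $Z_m\in\operatorname{Im}\cT_m$ for all $m\ge1$.
\end{proof}

By \eqref{eq:Pn}, $\cP_1\sn_1=-\sn_1-2\mu\sn_2-\sn_3=-\zeta''$, with $\zeta$ from \eqref{eq:zeta}. Also $\zeta'(0)=-\mu-\frac43$. So the first variation in the direction $\beta_*$ is
\begin{equation}\label{eq:Zstar}
Z^*=y\sin\vt+\zeta(\vt).
\end{equation}
The corresponding variation of the potential is $\dot W$ from \eqref{eq:Wdot}.

\subsection{The second variation}

\begin{lemma}\label{lem:second}
Let $\dot\beta$ be a monic polynomial of degree $n$, and let $u$ be the second variation of $U$ in the directions $\beta_*$ and $\dot\beta$. If $n\le1$, then $u(\pi,y)$ is constant. If $n\ge2$, then $u(\pi,y)$ is a polynomial of degree $n-1$ with leading coefficient $(-1)^n\frac{\pi\kappa_n}{2n(n-1)}$, where
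\[
\kappa_2=\frac9{20},\qquad\kappa_3=-\frac{25}{28},\qquad\kappa_n=-\frac{(2n-1)^2}{6(2n+1)(2n-3)}\quad(n\ge4).
\]
\end{lemma}

\begin{proof}
Let $Z$ and $\dot f$ be the first variations in the direction $\dot\beta$. Then $u$ has zero Cauchy data and solves \eqref{eq:rec} with the source
\[
S=-\dot W''Z-\dot f'Z^*+2\sin2\vt\,Z^*Z .
\]
This source has degree at most $n+1$ in $y$, so $u$ has degree at most $n$. That settles the case $n=0$.

For $n\ge1$, multiply $\dot\beta$ by $n$, so that $Z_n=\sn_n$. Put $g=2\sin2\vt\sin\vt=\cos\vt-\cos3\vt$. Then $u_n''+n^2u_n=g\,\sn_n$, and so
\[
u_n=\frac{\sn_{n-1}}{2(2n-1)}-\frac{\sn_{n+1}}{2(2n+1)}-\frac{\sn_{n-3}}{6(2n-3)}+\frac{\sn_{n+3}}{6(2n+3)}+c\,\sn_n
\]
for some constant $c$. In particular $u_n(\pi)=0$, which settles the case $n=1$.

Let $n\ge2$. By \eqref{eq:Pn} and \eqref{eq:rec}, for some constant $c'$,
\[
Z_{n-1}=-\frac{\sn_{n-2}}{2(2n-3)}-\frac n2\,\sn_n-\frac{\mu n}2\,\sn_{n+1}-\frac{(n+1)(2n-1)}{6(2n+1)}\,\sn_{n+2}+c'\,\sn_{n-1},
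\]
and
\begin{equation}\label{eq:level}
u_{n-1}''+(n-1)^2u_{n-1}=T\sn_n+gZ_{n-1}-\cP_nu_n,\qquad T=-\dot W''+2\sin2\vt\,\zeta .
\end{equation}
Since $16\sin^4\vt\cos\vt=2\cos\vt-3\cos3\vt+\cos5\vt$, we have
\[
T=-\cos\vt-\tfrac12\cos3\vt+\tfrac32\cos5\vt+\text{cosines of even frequency}.
\]
The right side of \eqref{eq:level} is a sine polynomial, and we need its coefficient of $\sn_{n-1}$. The terms containing $\mu$, $c$ or $c'$ do not contribute, either by the parity of the frequencies or because $\cP_n\sn_n$ does not contain $\sn_{n-1}$. The remaining terms give the following coefficients of $\sn_{n-1}$. The cases $n=2,3$ differ from the general one because $\sn_{-j}=-\sn_j$.
\[
\renewcommand{\arraystretch}{1.6}
\begin{array}{c|ccc}
 & T\sn_n & gZ_{n-1} & \cP_nu_n\\ \hline
n=2 & -\frac14 & -\frac{17}{20} & -\frac{31}{20}\\
n=3 & -\frac54 & -\frac{19}{28} & -\frac{29}{28}\\
n\ge4 & -\frac12 & -\frac n6-\frac1{4(2n-3)}-\frac1{12(2n+1)} & -\frac n6-\frac13-\frac1{12(2n-3)}-\frac1{4(2n+1)}
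\end{array}
\]
In each row, the first entry plus the second minus the third is $\kappa_n$. Therefore $u_{n-1}$ equals $-\frac{\kappa_n}{2(n-1)}\vt\cos(n-1)\vt$ plus a sine polynomial. Evaluate at $\vt=\pi$ and divide by $n$.
\end{proof}

\section{The Periodic Branch}\label{sec:periodic}

This section proves Proposition~\ref{prop:periodic}. The construction in Section~\ref{sec:construction} loses radius in $y$, so we first obtain a loss-free description of the map from $\beta$ to $U(\pi,\cdot)$.

\subsection{Complex null coordinates}
Take $\sigma=1$ in \eqref{eq:coords}. For $0\le\theta\le\pi$ and large complex $z$, define complex $(t,x)$ by
\[
x-\frac{i\pi}{2\gamma}\pm t=\rho\,e^{\pm i\theta/2},\qquad\rho^2=-4/z .
\]
In these coordinates
\begin{equation}\label{eq:boxz}
\Box=z\big(\partial_\theta^2+(z\partial_z)^2\big).
\end{equation}
The functions $\psi_\pm/(i\rho)$ are even in $\rho$ and equal $e^{\pm i\theta/2}+O(\rho^2)$. Thus $\vt-\theta$ and $y/z-1$ are holomorphic in $1/z$, smooth in $\theta$, and $O(1/z)$.

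At $\theta=0$ we have $F=0$ and $\vt=0$. At $\theta=\pi$ we have $G=0$ and $\vt=\pi$. Denote the values of $y$ there by $y_0(z)$ and $y_\pi(z)$. Both equal $z+O(1)$ and have real Laurent coefficients.

Fix a large $R_1$ depending only on $\nu$, and take $r$ so large that $re^{-2L}\ge3R_1$. For $R\ge R_1$ let $\cA^k_R$ be the Banach algebra of Laurent series $u=\sum_{n\in\mathbb Z}u_nz^n$ with the norm
\[
\sum_{n\in\mathbb Z}(1+|n|)^k\max(R^n,R_1^n)\,|u_n| .
\]
Uniformly in $R$, the functions $z^{-1}$, $\vt-\theta$ and $\vt_\theta-1$ have norm $O(1/R_1)$ in $\cA^1_R$.

We expand the data in Faber polynomials. Let $z_0(y)=y+O(1)$ be the inverse of $y_0$ near infinity, and let $\Phi_n(y)$ be the polynomial part of $z_0(y)^n$. It is real and monic of degree $n$. For $|y|<2r$,
\[
|\Phi_n(y)|=\Big|\frac1{2\pi i}\oint_{|\eta|=3r}\frac{z_0(\eta)^n}{\eta-y}\,d\eta\Big|\le3(4r)^n .
\]
The function $\Phi_n(y_0(z))-z^n$ contains only negative powers of $z$, and it is at most $4(4r)^n$ on $|z|=R_1/2$. Cauchy's estimates give $\|\Phi_n\circ y_0\|_{\cA^0_R}\le5R^n$ for $R\ge4r$.

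Let $E_R$ and $E'_R$ be the spaces of sequences $(c_n)_{n\ge0}$ and $(g_m)_{m\ge1}$ with the norms $\sum R^n|c_n|$ and $\sum m^2R^m|g_m|$. For $R\ge4r$, the map $c\mapsto\beta=\sum c_n\Phi_n$ is bounded from $E_R$ to $Y_r$, and $c\mapsto\beta\circ y_0$ is bounded from $E_R$ to $\cA^0_R$. We identify $c$ with $\beta$.

\subsection{The obstruction to periodicity}
For small $\beta\in Y_r$, expand
\[
U(\pi,y_\pi(z))=\sum_{m\in\mathbb Z}g_mz^m\quad\text{on }|z|=R_1,\qquad\text{and put}\quad\cO(\beta)=(g_m)_{m\ge1}.
\]
If $\cO(\beta)=0$, then $U(\pi,y)$ is constant. Indeed, $g(z)=\sum g_mz^m$ is then holomorphic and bounded outside the circle, so for $k\ge1$
\[
\oint U(\pi,y)\,y^{-k-1}dy=\oint_{|z|=R_1}g\,y_\pi^{-k-1}\,y_\pi'\,dz=0 .
\]

\begin{lemma}\label{lem:lossfree}
For every $R\ge4r$, $\cO$ is a holomorphic map from a neighborhood of $0$ in $E_R$ to $E_R'$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:coords} and \eqref{eq:boxz}, the function $u(\theta,z)=U(\vt,y)$ satisfies, for $z$ near the circle $|z|=R_1$,
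\[
u_{\theta\theta}+(z\partial_z)^2u=-z^{-1}f(u),\qquad u|_{\theta=0}=0,\qquad u_\theta|_{\theta=0}=v:=\vt_\theta(0,z)\big(1+\beta(y_0(z))\big).
\]
Put $\mathcal S(\theta)z^n=n^{-1}\sin(n\theta)z^n$ for $n\neq0$, and $\mathcal S(\theta)1=\theta$. This operator is strongly continuous in $\theta$ and maps $\cA^k_R$ to $\cA_R^{k+1}$ with norm at most $\pi$. Duhamel's formula reads
\begin{equation}\label{eq:duhamel}
u(\theta)=\mathcal S(\theta)v-\int_0^\theta\mathcal S(\theta-\theta')\,z^{-1}f(u(\theta'))\,d\theta' .
\end{equation}

Consider the ball $\sup_\theta\|u-\theta\|_{\cA^1_R}\le\frac12$ in $C([0,\pi];\cA^1_R)$. For small $\beta$, the function $f$ is bounded by an absolute constant within distance $2$ of $[0,\pi]$. So $f(u)$, defined by the Taylor series of $f$ at $\theta$, is bounded and Lipschitz on this ball, with absolute constants. For large $R_1$ and small $\beta\in E_R$, we have $\|v-1\|_{\cA^0_R}\le\frac1{4\pi}$, and the right side of \eqref{eq:duhamel} is a contraction of the ball. Its fixed point depends holomorphically on $\beta$.

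The same contraction estimate holds with $R_1$ in place of $R$. For small $\beta$, the corresponding ball contains both this fixed point and $U(\vt,y)$. So the two coincide.

Finally, $\mathcal S(\pi)z^n=0$ for $n\ne0$. Hence $u(\pi)$ differs by a constant from the integral term in \eqref{eq:duhamel}. That term lies in $\cA^2_R$ and depends holomorphically on $\beta$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:periodic}]
We have $\cO(0)=0$. By Lemma~\ref{lem:first} and the density of polynomials in $E_R$, also $\cO'(0)=0$. By Lemma~\ref{lem:second}, $\cO''(0)(\beta_*,\beta_*)=0$.

Let $\mathring E_R\subset E_R$ be the subspace where $c_0=c_1=0$. We claim that $Q=\cO''(0)(\beta_*,\cdot)$ is an isomorphism from $\mathring E_R$ to $E'_R$ when $R$ is large.

The matrix $Q_{mn}=(Q\Phi_n)_m$, with $m\ge1$ and $n\ge2$, does not depend on $R$. Since $y_\pi=z+O(1)$, Lemma~\ref{lem:second} shows that $Q_{mn}=0$ for $m\ge n$ and
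\[
(n-1)^2|Q_{n-1,n}|=\frac{\pi(n-1)}{2n}\,|\kappa_n| .
\]
The right side is bounded above and below by positive constants. So the entries with $m=n-1$ define an isomorphism whose inverse has norm at most $CR$.

For the other entries we apply Lemma~\ref{lem:lossfree} with the fixed radius $R_2=4r$. It gives $\sum_mm^2R_2^m|Q_{mn}|\le CR_2^n$. Hence, for $R\ge R_2$,
\[
\sum_{m\le n-2}m^2R^m|Q_{mn}|\le\Big(\frac R{R_2}\Big)^{n-2}CR_2^n=CR_2^2R^{n-2},
\]
with $C$ independent of $R$. These entries therefore define an operator of norm at most $CR_2^2R^{-2}$. A Neumann series proves the claim for large $R$. Fix such an $R$.

For $c\in\mathring E_R$ put
\[
\Gamma(\eps,c)=\eps^{-2}\,\cO\big(\eps(\beta_*+c)\big).
\]
This map is holomorphic near $(0,0)$, and $\Gamma(0,c)=\frac12\cO''(0)(\beta_*+c,\beta_*+c)$. Thus $\Gamma(0,0)=0$ and $\partial_c\Gamma(0,0)=Q$. The implicit function theorem gives a unique holomorphic curve $c(\eps)=O(\eps)$ with $\Gamma(\eps,c(\eps))=0$. It is real for real $\eps$, because $\cO$ commutes with complex conjugation.

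Put $\beta_\eps=\eps(\beta_*+c(\eps))$. Then $\cO(\beta_\eps)=0$, so $U(\pi,y)$ is independent of $y$. The expansion \eqref{eq:zeta} follows from \eqref{eq:Zstar}.
\end{proof}

\end{document}
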